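# Witnessing Lower Bounds on Markovian Couplings for Graph Colourings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Couplings are the classical means of proving rapid mixing for Markov chains on the $k$-colourings of a graph of maximum degree $\Delta$. For the Glauber dynamics on graphs of large girth, Markovian couplings have stood at $k\approx1.489\Delta$ for over twenty years. The only couplings known to go further look into the future.

We show that this is unavoidable. On almost every regular graph of large degree, with $\Delta+2\le k\le(1.489\ldots-o(1))\Delta$, every Markovian coupling needs exponential time to coalesce. This holds even if it may look a small linear number of steps ahead, and the constant matches the known upper bound. We also find an absolute $\varepsilon_0>0$ such that the same holds below $(1+\varepsilon_0)\Delta$ for every flip dynamics with flips of bounded size.

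The proofs adapt an inductive derivation system for lower bounds on behavioural distances. Its witnesses refer to one copy of the chain at a time, and so apply to all couplings at once.

## 1. Introduction

Sampling a uniformly random proper $k$-colouring of a graph with $n$ vertices and maximum degree $\Delta$ is a central problem in Markov chain Monte Carlo. The *Glauber dynamics*, which recolours one random vertex at a time, is conjectured to mix rapidly whenever $k\ge\Delta+2$ [Jer95]. The classical tool is a *coupling*, which runs two copies of the chain so that they meet quickly. Most couplings in use are *Markovian*: each joint step is chosen without knowledge of later steps.

Two lines of work have taken Markovian couplings below Jerrum's bound $k>2\Delta$. On general graphs, couplings of the *flip dynamics* have reached $11\Delta/6$ [Vig00], slightly less [CDM+19], and then $1.809\Delta$ [CV25]. On graphs of large girth and degree, couplings of the Glauber dynamics have reached $\alpha^*\Delta$ [Mol04, Hay03, DFHV13], where $\alpha^*=1.489\ldots$ solves
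$$\alpha=2-e^{-1/\alpha}.$$
To reach $(1+\varepsilon)\Delta$, Hayes and Vigoda [HV03] introduced a non-Markovian coupling that acts on linearly many updates at once. Jain, Mizgerd and Vigoda [JMV26] recently completed its analysis and extended it to constant degree.

These works leave open whether looking ahead is necessary. It is not enough to show that a single step fails to contract the Hamming distance. Chen et al. [CDM+19] found such an obstruction at $11/6$, and then overcame it both by following a coupling for many steps and by changing the metric. We settle the question with lower bounds that allow for both techniques.

**Witnesses.** A lower bound must hold against every coupling. The same difficulty arises for behavioural distances on labelled Markov chains, which are failure probabilities of optimal Markovian couplings [CBW12]. Turkenburg, Beohar, van Breugel, Kupke and Rot [TBB+26] bound these distances from below by derivations that never mention a coupling. A proof step names a function whose expectation separates two states, and recursively justifies the differences between its values. We adapt this idea to couplings with lookahead.

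**Tests.** Our witnesses come from local *tests* on colourings. A disagreement between two colourings disappears at some rate, but it also makes nearby vertices evolve differently. A test measures both effects in each copy separately. On an expander, the effects of different disagreements add up. If their sum is positive, no coupling can push the Hamming distance below a certain linear level.

**Contributions.** For large fixed $\Delta$ and almost all $\Delta$-regular graphs, we exhibit $\rho>0$ such that couplings looking at most $\rho n$ steps ahead keep the two copies at distance $\rho n$ for $e^{\rho n}$ steps. Specifically:

- We give a sound derivation system for such bounds (Section 3), and construct derivations from a local criterion (Sections 4 and 5).
- We prove the bound for the heat-bath and Metropolis Glauber dynamics when $\Delta+2\le k\le\alpha^*\Delta-\Delta^{3/4}$ (Theorem 6.2).
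- We prove it for every flip dynamics with bounded flips when $\Delta+2\le k\le(1+\varepsilon_0)\Delta$, where $\varepsilon_0>0$ is absolute (Theorem 6.2).
- We deduce lower bounds for contraction in arbitrary metrics and for coupling from the past (Corollary 6.5).

In particular, no Markovian coupling of any of these chains can prove Jerrum's conjecture.

**Related Work.** The closest result is due to Kumar and Ramesh [KR01]. They showed that Markovian couplings of the Jerrum–Sinclair chain for matchings take exponential time on a specially constructed graph. The idea that every coupling drifts away from the diagonal is theirs.

For colourings, the earlier obstructions we know concern one step from a worst-case configuration. They are stated for the Hamming metric [CDM+19] and for bounding chains [DLYZ26]. Detherage [Det25] gives a one-step obstruction for basis exchange walks on matroids.

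The count leading to $\alpha^*$ is Molloy's [Mol04], and our bookkeeping of two-coloured components follows Vigoda [Vig00]. We use stationarity to avoid bad colourings as in [HV06].

Spectral methods give rapid mixing inside our range, for $k\ge\Delta+3$ at large girth [CLMM23] and for $k>1.368\Delta$ on all graphs of large degree [Yan26]. Our results show that these theorems have no proof by a Markovian coupling of the Glauber dynamics.

**Notation.** Throughout, $G$ is a $\Delta$-regular graph on $n$ vertices, $\Delta+2\le k\le2\Delta$, and $\theta:=\Delta/k$. We write $\Omega$ for the set of proper $k$-colourings, $\pi$ for the uniform distribution on $\Omega$, and $d$ for the Hamming distance. A property holds for *almost all* $\Delta$-regular graphs if its probability for a uniformly random one tends to $1$, with $\Delta$ fixed and $n\to\infty$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on the cut-off $N$ defined below.

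## 2. Couplings of Colouring Chains

For $x\in\Omega$, let $F_x(v)$ be the set of colours used by no neighbour of $v$. For $c\ne x_v$, the *Kempe component* $K_x(v,c)$ is the component of $v$ in the subgraph induced by the colours $x_v$ and $c$. To *flip* it is to exchange these two colours on it.

**Definition 2.1.** *Flip parameters with cut-off $N$* are numbers $1=p_1\ge p_2\ge\dots\ge0$ with $p_j=0$ for $j>N$. The *flip dynamics* chooses a vertex $v$ and a colour $c$ uniformly. If $c\ne x_v$, it flips $K_x(v,c)$ with probability $p_j/j$, where $j=|K_x(v,c)|$. The case $N=1$ is the *Metropolis Glauber dynamics*.

The *heat-bath Glauber dynamics* gives a uniform vertex $v$ a uniform colour from $F_x(v)$. For this chain we also put $N=1$.

We write $P$ for the transition matrix of any of these chains. It is symmetric, so $\pi$ is stationary. A step changes at most $N$ vertices, and changes a given vertex with probability at most $1/n$. The *rate* of a move is $n$ times its probability. Thus a Kempe component of size $j$ flips at rate $p_j/k$.

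**Definition 2.2.** A *coupling* is a process $(X_i,Y_i)_{i\ge0}$ whose two components are each Markov chains with matrix $P$. It has *lookahead* $\ell$ if, for every $i$, the law of $X_{i+\ell+1}$ given $X_0,\dots,X_{i+\ell}$ and $Y_0,\dots,Y_i$ is $P(X_{i+\ell},\cdot)$, and likewise with $X$ and $Y$ exchanged.

By the tower property, lookahead $\ell$ implies every larger lookahead.

**Example 2.3.** Markovian couplings have lookahead $0$. So do couplings whose steps depend on the whole past, and those assembled from one-step couplings by path coupling [BD97].

Now cut time into blocks of $\ell$ steps and, given the past, couple the two runs in each block arbitrarily. This has lookahead $\ell$, since the block containing time $i$ ends by time $i+\ell$.

**Definition 2.4.** The chain $P$ is *$\rho$-resistant* if there is a set $\Omega_0$ with $\pi(\Omega_0)\ge1-e^{-\rho n}$ such that the following holds. For all $x\in\Omega_0$ and $y\in\Omega$ with $d(x,y)\ge n/\Delta$, every coupling from $(x,y)$ with lookahead at most $\rho n$ satisfies
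$$\Pr\big[d(X_i,Y_i)\ge\rho n\text{ for all }i\le e^{\rho n}\big]\ge1-e^{-\rho n}.$$

## 3. Proof System

Fix a distance $m$, a lookahead $\ell$, a round length $t\ge\ell$, and a set $\mathrm{Bad}\subseteq\Omega$. The judgment $x\mathrel{\#^j_\varepsilon}y$ will mean that, with probability at least $\varepsilon$, the copies stay $m$ apart for $j$ rounds or the first copy visits $\mathrm{Bad}$.

A coupling may have learnt something about the next $\ell$ steps, so we treat these as adversarial. For $f\colon\Omega\to[0,1]$, let $P^-f(x)$ and $P^+f(x)$ be the minimum and maximum of $(P^{t-\ell}f)(x')$ over all $x'$ with $P^\ell(x,x')>0$.

**Definition 3.1.** For $\varepsilon,\varepsilon'\in[0,1]$ and $f,g\colon\Omega\to[0,1]$, the rules are
$$\frac{d(x,y)\ge m}{x\mathrel{\#^0_1}y}\,(\mathrm{lab})\qquad\frac{x\in\mathrm{Bad}}{x\mathrel{\#^j_1}y}\,(\mathrm{bad})\qquad\frac{x\mathrel{\#^j_{\varepsilon'}}y\quad\varepsilon\le\varepsilon'}{x\mathrel{\#^j_\varepsilon}y}\,(\mathrm{weak})$$
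$$\frac{d(x,y)\ge m\qquad\forall x',y'.\ f(x')>g(y')\Rightarrow x'\mathrel{\#^j_{f(x')-g(y')}}y'\qquad P^-f(x)-P^+g(y)\ge\varepsilon}{x\mathrel{\#^{j+1}_\varepsilon}y}\,(\mathrm{exp})$$

The last rule is modelled on the expectation rule of [TBB+26]. It uses two functions because our judgments are not symmetric.

### 3.1. Soundness

Given a coupling, let $\mathcal F_i$ be the joint history up to time $i$. Let $\mathcal A_{i,j}$ be the event that $d(X_{i+ht},Y_{i+ht})\ge m$ for all $0\le h\le j$, or $X_{i+ht}\in\mathrm{Bad}$ for some $0\le h\le j$.

**Theorem 3.2 (Soundness).** If $x\mathrel{\#^j_\varepsilon}y$ is derivable, then for every coupling with lookahead $\ell$ and every $i$, we have $\Pr[\mathcal A_{i,j}\mid\mathcal F_i]\ge\varepsilon$ on the event $(X_i,Y_i)=(x,y)$.

*Proof.* We use induction on the derivation. Only (exp) needs an argument. The induction hypothesis gives
$$\Pr[\mathcal A_{i+t,j}\mid\mathcal F_{i+t}]\ge f(X_{i+t})-g(Y_{i+t}),$$
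the inequality being trivial where the right side is not positive. Since $d(x,y)\ge m$, the event $\mathcal A_{i+t,j}$ implies $\mathcal A_{i,j+1}$.

Given $\mathcal F_i$ and $X_{i+1},\dots,X_{i+\ell}$, the law of $X_{i+t}$ is $P^{t-\ell}(X_{i+\ell},\cdot)$, by Definition 2.2 and the tower property. Hence $\mathbb E[f(X_{i+t})\mid\mathcal F_i]\ge P^-f(x)$. Similarly $\mathbb E[g(Y_{i+t})\mid\mathcal F_i]\le P^+g(y)$. Taking conditional expectations in the display finishes the proof. ∎

### 3.2. Derivations from drift

A single round of separation can be repeated many times.

**Lemma 3.3.** Suppose that for all $x\notin\mathrm{Bad}$ and $y$ with $d(x,y)\ge m$, there are $U,W\subseteq\Omega$ with
$$d(U,W)\ge m,\qquad P^-\mathbf 1_U(x)\ge1-q,\qquad P^-\mathbf 1_W(y)\ge1-q.$$
Then $x\mathrel{\#^j_{1-2jq}}y$ is derivable whenever $d(x,y)\ge m$ and $2jq<1$.

*Proof.* For $j=0$ use (lab). For the step to $j+1$, use (bad) and (weak) if $x\in\mathrm{Bad}$. Otherwise apply (exp) with $f=(1-2jq)\mathbf 1_U$ and $g=1-\mathbf 1_W$. Its obligations concern only pairs in $U\times W$, and hold by induction. Finally,
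$$P^-f(x)-P^+g(y)\ge(1-2jq)(1-q)-q\ge1-2(j+1)q.\qquad∎$$

We obtain $U$ and $W$ as level sets of the following functions.

**Definition 3.4.** A *test* is a sum $\varphi=\sum_h\varphi_h$ with the following properties. Each $\varphi_h$ depends only on the colours of a set $S_h$ of at most $2N$ vertices, and is non-expansive for $d$. The sets $S_h$ are pairwise disjoint. The *drift* of $\varphi$ is $L\varphi:=n(P\varphi-\varphi)$.

A test is itself non-expansive. Moreover, $|L\varphi_h|\le|S_h|$, and $L\varphi_h$ depends only on the colours within distance $N$ of $S_h$. A given vertex therefore affects at most $\Delta^{N+1}$ of these drifts. With $\Lambda:=4N\Delta^{N+1}$, this gives
$$|L\varphi|\le n,\qquad|L\varphi(z)-L\varphi(z')|\le\Lambda\,d(z,z').\tag{1}$$

**Proposition 3.5.** Fix $\Delta,N$ and $\gamma,\delta,\kappa\in(0,1)$ with $\gamma\le1/\Delta$. There is $\rho>0$ such that the following holds for large $n$. Suppose that $\pi(\mathrm{Bad})\le e^{-\kappa n}$, and that each pair $(x,y)$ with $x\notin\mathrm{Bad}$ and $\gamma n\le d(x,y)\le2\gamma n$ has a test $\varphi$ with
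$$\varphi(x)-\varphi(y)=d(x,y),\qquad L\varphi(x)-L\varphi(y)\ge\delta n.$$
Then $P$ is $\rho$-resistant.

*Proof.* Put
$$m=\gamma n,\qquad t=\Big\lfloor\frac{\gamma\delta n}{8\Lambda N}\Big\rfloor,\qquad\ell=\Big\lfloor\frac{\delta t}{16N}\Big\rfloor,\qquad q=\exp\Big(-\frac{\delta^2t}{128N^2}\Big).$$
We check the hypothesis of Lemma 3.3. In one round a copy moves by at most $Nt\le m/8$. So if $d(x,y)>2m$, we can take the balls of radius $Nt$ around $x$ and $y$.

Otherwise let $\varphi$ be the given test, and put
$$U=\{z:\varphi(z)\ge\varphi(x)+\tfrac tnL\varphi(x)-\tfrac{\delta t}2\},\qquad W=\{z:\varphi(z)\le\varphi(y)+\tfrac tnL\varphi(y)+\tfrac{\delta t}2\}.$$
For $x'\in U$ and $y'\in W$ we have $d(x',y')\ge\varphi(x')-\varphi(y')\ge d(x,y)\ge m$.

Let $Z_0=x,Z_1,\dots,Z_t$ be a run of the chain whose first $\ell$ steps are fixed arbitrarily. Then
$$\varphi(Z_t)-\varphi(x)-\tfrac tnL\varphi(x)=\Big[\varphi(Z_\ell)-\varphi(x)-\tfrac\ell nL\varphi(x)\Big]+\frac1n\sum_{i=\ell}^{t-1}\big(L\varphi(Z_i)-L\varphi(x)\big)+\xi,$$
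where $\xi$ is a sum of at most $t$ martingale differences, each bounded by $2N$.

By (1), the first term has absolute value at most $2N\ell\le\delta t/8$, and the second at most $\Lambda Nt^2/n\le\delta t/8$. Azuma's inequality gives $\Pr[\xi\le-\delta t/4]\le q$. Thus $P^-\mathbf 1_U(x)\ge1-q$, and the argument for $W$ is symmetric.

Choose $\rho\le\min(\gamma/2,\kappa/4)$ so that $\rho n\le\ell$ and $q\le e^{-4\rho n}$ for large $n$. Put $j=\lceil e^{\rho n}\rceil$, and let $\beta(x)$ be the probability that the chain from $x$ lies in $\mathrm{Bad}$ at one of the times $0,t,\dots,jt$. By stationarity,
$$\mathbb E_\pi\beta\le(j+1)e^{-\kappa n}\le3e^{-3\rho n}.$$
Markov's inequality shows that $\Omega_0:=\{\beta\le e^{-\rho n}/2\}$ has measure at least $1-e^{-\rho n}$.

Now let $x\in\Omega_0$ and $d(x,y)\ge n/\Delta\ge m$. By Lemma 3.3 and Theorem 3.2, the distance is at least $m$ at all times $0,t,\dots,jt$, except with probability $2jq+\beta(x)\le e^{-\rho n}$. Between these times it is at least $m-2Nt\ge\rho n$. ∎

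## 4. Typical Colourings

We next define the drift that a single disagreement will contribute, and estimate it for most colourings. From now on,
$$r:=N+2,\qquad\gamma:=(2\Delta^r)^{-4},\qquad\eta:=\gamma/(4\Delta).$$

Suppose the ball of radius $r$ around $v$ induces a tree. For a neighbour $w$ of $v$, let $T_w$ be the component of $w$ in this tree after deleting $v$. Fix $x\in\Omega$, put $a=x_v$, and let $b\ne a$ be another colour.

Consider a neighbour $w$ of colour $c\ne b$. Let $C^a_w$ and $C^b_w$ be the components of $w$ in the subgraphs of $T_w$ coloured $\{a,c\}$ and $\{b,c\}$. They meet only in $w$. Write $A,B$ for their sizes. Write $A_h,B_h$, for $1\le h\le J$, for the corresponding sizes at the $J$ other neighbours of $v$ with colour $c$. Put
$$A'=1+\sum_{h\le J}A_h,\qquad B'=1+\sum_{h\le J}B_h,\qquad\sigma=p_A-p_{A+A'},\qquad\tau=p_B-p_{B+B'}.$$

**Definition 4.1.** The *gain* of $w$ is
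$$\operatorname{gain}(w):=(A-1)\sigma+(B-1)\tau+\max(\sigma,\tau)+\mathbf 1_{J=1}\big(\min(A,A_1)-1\big)p_{A+A'}.\tag{2}$$
It lies in $[0,3N]$. The *score* of $(v,b)$ is
$$\operatorname{score}_x(v,b):=\frac1k\Big(\sum_{w\sim v,\ x_w\ne b}\operatorname{gain}(w)-\sum_{c\ne a}p_{|K_x(v,c)|}\Big).$$

**Example 4.2.** For $N=1$, the gain of $w$ is $1$ unless both $a$ and $b$ occur on its children, in which case it is $0$. The second sum counts the other colours free at $v$. These are the two quantities compared in [Mol04].

For large $\Delta$ the components resemble Poisson branching processes. Let $J$ be Poisson with mean $\theta$. Let $A,B,A_1,B_1,\dots$ be total sizes of Galton–Watson trees with Poisson($\theta$) offspring, all these variables being independent. Define $\operatorname{gain}$ from them by (2), and put
$$\Psi_p(\theta):=\theta\,\mathbb E[\operatorname{gain}]-\mathbb E[p_A].$$

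**Definition 4.3.** A vertex $v$ is *typical* in $x$ if its $r$-ball induces a tree and:

- (T1) $\big||F_x(u)|-ke^{-\theta}\big|\le\Delta^{2/3}$ for $u=v$ and for every neighbour $u$ of $v$;
- (T2) no colour occurs on more than $\Delta^{1/6}$ neighbours of $v$;
- (T3) $\operatorname{score}_x(v,b)\ge\Psi_p(\theta)-\Delta^{-1/3}$ for every $b\ne x_v$.

Typicality depends only on the $r$-ball. Let $\nu$ be the following measure on colourings of the infinite $\Delta$-regular tree. The root is uniform, and each child is independently uniform among the colours other than its parent's. This measure does not depend on the choice of root.

**Lemma 4.4.** For $\Delta$ large in terms of $N$, the root is atypical under $\nu$ with probability at most $\eta$.

*Proof.* Condition on the root colour $a$, so that the coloured trees $T_w$ are independent.

The number of free colours at the root has mean $ke^{-\theta}+O(1)$, and each neighbour affects it by at most $1$. McDiarmid's inequality and a union bound show that (T1) fails with probability at most $2(\Delta+1)e^{-\Delta^{1/3}/2}$. Condition (T2) fails with probability at most $k/\lceil\Delta^{1/6}\rceil!$.

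For (T3), fix $b$. The gain of a neighbour is determined by $O(N)$ counts of children of one or two specified colours, because we may stop exploring once a size exceeds $N$. Each child has a specified permissible colour with probability $1/(k-1)$. These counts can therefore be coupled with independent Poisson($\theta$) variables, with failure probability $O(1/\Delta)$. The same applies to $p_{|K_x(v,c)|}$. Hence the expected score is $\Psi_p(\theta)+O(1/\Delta)$.

Recolouring one tree $T_w$ changes at most two terms of the second sum in the score. Besides the gain of $w$, it can change only the gains of neighbours with the old or new colour of $w$. If more than $N$ other neighbours have such a colour, their gains are unchanged, since $p_{A+A'}=p_{B+B'}=0$ throughout. So the score changes by $O(1/k)$.

By McDiarmid's inequality and a union bound over $b$, condition (T3) fails with probability at most $ke^{-\Omega(\Delta^{1/3})}$. All three bounds decay faster than any power of $\Delta$, whereas $\eta=\Delta^{-O(1)}$. ∎

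To pass to finite graphs we use Jonasson's theorem [Jon02]: *for $k\ge\Delta+1$, the uniform proper $k$-colourings of the $\Delta$-regular tree have a unique Gibbs measure.* That measure is $\nu$.

It follows that there is a radius $R>r$ with this property: for every colouring of the sphere of radius $R$, a uniform proper extension to the ball has a law on the $r$-ball within $\eta$ of $\nu$ in total variation. Indeed, a subsequential limit of counterexamples would be a second Gibbs measure.

Call a vertex of $G$ *tree-like* if its $R$-ball induces a tree. Let $\mathrm{Bad}$ be the set of colourings with more than $\gamma n/\Delta$ atypical vertices.

**Lemma 4.5.** Let $\Delta$ be as in Lemma 4.4. There is $\kappa>0$ such that, for large $n$, if all but $\eta n$ vertices are tree-like then $\pi(\mathrm{Bad})\le e^{-\kappa n}$.

*Proof.* Greedily divide the tree-like vertices into $Q=\Delta^{2R+1}$ classes, each with pairwise distances greater than $2R$. Fix a class $I$, and condition on the colours outside the $(R-1)$-balls around its members. These balls are then independent, and each centre is atypical with probability at most $2\eta$.

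By Hoeffding's inequality, at most $2\eta|I|+\eta n/Q$ centres are atypical, except with probability $e^{-2\eta^2n/Q^2}$. Sum over the classes and add the vertices that are not tree-like. This gives at most $4\eta n=\gamma n/\Delta$ atypical vertices, except with probability $Qe^{-2\eta^2n/Q^2}$. ∎

## 5. Constructing Tests from Disagreements

We have no control over where a coupling places its disagreements. The following form of expansion lets us add up their scores regardless.

**Definition 5.1.** For a set $S$ of vertices, let $H(S)$ consist of the edges with an endpoint at distance less than $r$ from $S$. A *branch* of $S$ is a component of $H(S)-S$ that is a tree and is joined to $S$ by exactly one edge $vw$, with $v\in S$. We call $w$ its *root* and say that it is *attached at* $v$.

Distinct branches are disjoint. A branch vertex at distance less than $r$ from $v$ has all its neighbours in the branch or equal to $v$. If the $r$-ball around $v$ induces a tree, the branch is $T_w$.

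**Lemma 5.2.** For $\Delta\ge3$, almost all $\Delta$-regular graphs have these properties. All but $\eta n$ vertices are tree-like, and every set $S$ with $|S|\le2\gamma n$ has at least $(\Delta-6)|S|$ branches.

The proof is in Appendix A.

**Theorem 5.3.** Let $\Delta$ be large in terms of $N$, and suppose $\Psi_p(\theta)\ge\Delta^{-1/4}/10$. Then there is $\rho>0$ such that the flip dynamics with parameters $p$ is $\rho$-resistant on almost all $\Delta$-regular graphs. For $N=1$, the same holds for the heat-bath dynamics.

*Proof.* Let $G$ be as in Lemma 5.2. By Lemma 4.5, it suffices to construct the tests required by Proposition 3.5. Fix $x\notin\mathrm{Bad}$ and $y\in\Omega$ whose disagreement set $D$ satisfies $\gamma n\le|D|\le2\gamma n$. The *contribution* of a term $\varphi_h$ is $L\varphi_h(x)-L\varphi_h(y)$. We first treat the flip dynamics.

**Disagreements.** For each $v\in D$, include the term $z\mapsto\mathbf 1[z_v=x_v]$. All other terms will depend on vertices outside $D$, so $\varphi(x)-\varphi(y)=|D|$. The term at $v$ contributes at least
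$$-\frac1k\sum_{c\ne x_v}p_{|K_x(v,c)|}-\frac1k\ \ge\ -2.\tag{3}$$

Let $e_v$ count the neighbours of $v$ that are not roots of branches of $D$ attached at $v$. Then $\sum_{v\in D}e_v\le6|D|$. Call $v$ *active* if it is typical in $x$ and $e_v\le\sqrt\Delta$. At most
$$\gamma n/\Delta+6|D|/\sqrt\Delta\le7|D|/\sqrt\Delta$$
vertices of $D$ are inactive. We add nothing further for them.

**Branches.** Let $v$ be active, with $a=x_v$ and $b=y_v$. Call a colour *spoilt* if one of the $e_v$ non-root neighbours has it in $x$ or in $y$. By (T2), at most $2\Delta^{2/3}$ neighbours of $v$ have a spoilt colour in $x$.

Let $w$ be a neighbour whose colour $c=x_w$ is not spoilt. Then $w$ is a root, so $y_w=c$ and $c\ne b$. The neighbours of $v$ with colour $c$ are the same in $x$ and $y$. All of them are roots, and $x=y$ on their branches. We use the notation of Definition 4.1 for $w$.

Suppose $A\le N$ and $u\in C_w^a$. Let $\bar u$ be the colour in $\{a,c\}$ that $u$ does not have. The set $C^a_w$ lies within distance $N<r$ of $v$, so its only neighbour outside the branch is $v$. Consequently:

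- In $y$, the vertex $v$ has colour $b\notin\{a,c\}$, so $K_y(u,\bar u)=C_w^a$. Thus $u$ takes colour $\bar u$ at rate $p_A/k$.
- In $x$, we have $K_x(u,\bar u)=K_x(v,c)$. This has size $A+A'$ if $A+A'\le N$, and size greater than $N$ otherwise. The rate is $p_{A+A'}/k$.

The term $-\mathbf 1[z_u=\bar u]$ therefore contributes $\sigma/k$.

Now suppose $B\le N$ and $u\in C_w^b$, and let $\tilde u$ be the colour in $\{b,c\}$ that $u$ does not have. The same argument, with $x$ and $y$ exchanged, shows that $+\mathbf 1[z_u=\tilde u]$ contributes $\tau/k$.

Include these terms for all such $u\ne w$. At $w$, which lies in both sets, include only the available term with the larger contribution, if there is one. We have $\sigma=0$ when $A>N$, and $\tau=0$ when $B>N$. So we obtain the first three summands of (2), divided by $k$.

**Pairs of branches.** Suppose $c$ occurs on exactly two neighbours $w,w_1$, and $A+A'\le N$. Let $f(z)$ count the vertices $u\in C_w^a\setminus\{w\}$ with $z_u=\bar u$. Define $f_1$ likewise for $w_1$. The terms already placed on these vertices sum to $-f-f_1$. Replace them by the single term
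$$-|f-f_1|=-f-f_1+2\min(f,f_1),$$
which is non-expansive and depends on at most $2N$ vertices.

Both counts vanish at $x$ and at $y$. From $y$, no single flip makes both positive. From $x$, flipping $K_x(v,c)$ raises them to $A-1$ and $A_1-1$. The contribution therefore increases by at least
$$\tfrac2k\big(\min(A,A_1)-1\big)p_{A+A'}.$$
This accounts for the last summand of (2) at both $w$ and $w_1$. If $A+A'>N$, that summand is zero.

**Summation.** Our terms depend on disjoint sets, so $\varphi$ is a test. By (3) and (T3), an active vertex and its branches together contribute at least
$$\operatorname{score}_x(v,b)-\frac{1+6N\Delta^{2/3}}k\ \ge\ \Psi_p(\theta)-O(\Delta^{-1/3})\ \ge\ \frac{\Delta^{-1/4}}{20}.\tag{4}$$
Hence, for large $\Delta$,
$$L\varphi(x)-L\varphi(y)\ge\Big(1-\frac7{\sqrt\Delta}\Big)\frac{\Delta^{-1/4}}{20}|D|-\frac{14|D|}{\sqrt\Delta}\ge\frac{|D|}{\sqrt\Delta}.$$
Proposition 3.5 applies with $\delta=\gamma/\sqrt\Delta$.

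**Heat-bath dynamics.** Use the test constructed for $N=1$. Its terms lie at vertices of $D$ and at roots. Inactive vertices still contribute at least $-2$.

For an active $v$, each rate involved is the Metropolis rate multiplied by $k/|F_z(u)|$. Here $z\in\{x,y\}$, and $u$ is $v$ or a root attached at $v$. Such a vertex $u$ has at most $\sqrt\Delta$ neighbours in $D$. By (T1), every one of these factors is therefore $e^\theta+O(\Delta^{-1/3})$.

The Metropolis rates involved sum to $O(1)$. So the contribution of $v$ and its roots is $e^\theta$ times the Metropolis contribution, up to $O(\Delta^{-1/3})$. Thus the final bound in (4) still holds, and the summation is unchanged. ∎

## 6. Thresholds

It remains to find where $\Psi_p$ is positive.

**Lemma 6.1.**

1. For $N=1$, we have $\Psi_p(\theta)=e^{-\theta}\big(\theta(2-e^{-\theta})-1\big)$.
2. There is $\varepsilon_0\in(0,1/2)$ such that $\Psi_p(\theta)\ge1/30$ for all $\theta\in[1-\varepsilon_0,1)$ and all flip parameters $p$, whatever their cut-off.

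*Proof.* By the branching property, $A'$ is an independent copy of $A$. The total progeny formula [Dwa69] gives
$$\Pr[A=j]=\frac{e^{-\theta j}(\theta j)^{j-1}}{j!},\qquad\Pr[A+A'=j]=\frac2j\cdot\frac{e^{-\theta j}(\theta j)^{j-2}}{(j-2)!}\quad(j\ge2).$$
Thus $\theta\Pr[A+A'=j]=\frac{2(j-1)}j\Pr[A=j]$. Since $A$ and $A'$ are exchangeable,
$$\theta\,\mathbb E[(2A-1)p_{A+A'}]=\theta\,\mathbb E[(A+A'-1)p_{A+A'}]=\mathbb E\Big[\frac{2(A-1)^2}Ap_A\Big].$$

Write $\max(\sigma,\tau)=\tau+(\sigma-\tau)_+$. By symmetry, $\mathbb E[(A-1)\sigma+B\tau]=\mathbb E[(2A-1)\sigma]$. Substituting into the definition of $\Psi_p$ yields
$$\begin{aligned}\Psi_p(\theta)={}&\mathbb E\Big[p_A\Big(\frac{2(A-1)}A-(1-\theta)(2A-1)\Big)\Big]+\theta\,\mathbb E(\sigma-\tau)_+\\&+\theta^2e^{-\theta}\,\mathbb E\big[(\min(A,A_1)-1)\,p_{1+A+A_1}\big].\end{aligned}\tag{5}$$
For $N=1$ the three terms are $-(1-\theta)e^{-\theta}$, $\theta e^{-\theta}(1-e^{-\theta})$ and $0$. This proves the first claim.

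In general, when $A=1$ and $B\ge2$ we have $\sigma\ge1-p_2$ and $\tau\le p_2$. Hence
$$\theta\,\mathbb E(\sigma-\tau)_+\ge\theta e^{-\theta}(1-e^{-\theta})(1-2p_2)_+.\tag{6}$$
The first term of (5) is at least $p_2\theta e^{-2\theta}-2(1-\theta)\mathbb E[Ap_A]$. For $\theta\in[1/2,1]$ we have $1-e^{-\theta}\ge e^{-\theta}/2$, and so
$$p_2\theta e^{-2\theta}+\theta e^{-\theta}(1-e^{-\theta})(1-2p_2)_+\ge\tfrac12\theta e^{-2\theta}\ge\tfrac1{15}.$$

Let $M$ be a positive integer. Since $p$ is non-increasing and $\mathbb EA=1/(1-\theta)$, we have $(1-\theta)\mathbb E[Ap_A]\le(1-\theta)M+p_M$. The last term of (5) is at least $p_M\mu_M(\theta)$, where
$$\mu_M(\theta):=\theta^2e^{-\theta}\,\mathbb E\big[(\min(A,A_1)-1)\mathbf 1_{1+A+A_1\le M}\big].$$
Together,
$$\Psi_p(\theta)\ge\tfrac1{15}-2(1-\theta)M+p_M\big(\mu_M(\theta)-2\big).$$

At $\theta=1$ the variable $A$ is finite almost surely, and Stirling's formula shows that $\Pr[A\ge j]$ has order $j^{-1/2}$. Thus $\mathbb E\min(A,A_1)=\sum_j\Pr[A\ge j]^2=\infty$, and we can fix $M$ with $\mu_M(1)>2$. The function $\mu_M$ is continuous and does not depend on $p$. Choose $\varepsilon_0\le1/(60M)$ so that $\mu_M\ge2$ on $[1-\varepsilon_0,1]$. ∎

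**Theorem 6.2 (Lower bounds for couplings).** In each of the following cases there is $\rho>0$ such that the chain is $\rho$-resistant on almost all $\Delta$-regular graphs.

1. The chain is the heat-bath or Metropolis Glauber dynamics, $\Delta$ exceeds an absolute constant, and
$$\Delta+2\le k\le\alpha^*\Delta-\Delta^{3/4}.$$
2. The chain is any flip dynamics with cut-off $N$, the degree $\Delta$ is large in terms of $N$, and
$$\Delta+2\le k\le(1+\varepsilon_0)\Delta.$$

For every fixed $g$, the same holds for almost all $\Delta$-regular graphs of girth at least $g$.

*Proof.* The function $\theta(2-e^{-\theta})-1$ vanishes at $1/\alpha^*$ and has derivative at least $1$. In the first case, $\theta-1/\alpha^*\ge\Delta^{-1/4}/(\alpha^*)^2$. Lemma 6.1 then gives
$$\Psi_p(\theta)\ge\frac{\Delta^{-1/4}}{e(\alpha^*)^2}\ge\frac{\Delta^{-1/4}}{10}.$$
In the second case $\theta\ge1-\varepsilon_0$, so $\Psi_p(\theta)\ge1/30$. Theorem 5.3 applies in both cases.

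For the last claim, a random $\Delta$-regular graph has girth at least $g$ with probability bounded away from zero [Bol80]. ∎

**Remark 6.3.** At girth large in terms of $\Delta$, the Glauber dynamics mixes in $O(n\log n)$ steps for all $k\ge\Delta+3$ [CLMM23]. Theorem 6.2 therefore separates mixing time from Markovian coupling time exponentially.

Known couplings also show that the first case is tight in two respects.

- For $k>(\alpha^*+\varepsilon)\Delta$, large $\Delta$ and girth at least $7$, Dyer, Frieze, Hayes and Vigoda [DFHV13] prove $O(n\log n)$ mixing of the heat-bath dynamics. They iterate a one-step coupling, which has lookahead $0$. So $\alpha^*$ is the exact asymptotic threshold for this chain on random regular graphs of girth at least $7$.
- For $k\ge(1+\varepsilon)\Delta$ on the same graphs, [JMV26] couples the Metropolis dynamics using blocks of $O(n)$ steps. So the linear order of our lookahead cannot be increased.

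**Example 6.4.** Particular flip parameters give explicit constants. Take Vigoda's choice $p=(1,\frac{13}{42},\frac16,\frac2{21},\frac1{21},\frac1{84})$ and $\theta\ge5/6$. In the first term of (5), the values $A=2,\dots,5$ contribute non-negatively, and $A=6$ contributes at least $-1/504$. With (6), we obtain
$$\Psi_p(\theta)\ge e^{-\theta}\Big(\tfrac8{21}\theta(1-e^{-\theta})-(1-\theta)\Big)-\tfrac1{504}.$$
The bracket is increasing and exceeds $0.012$ at $\theta=5/6$, so $\Psi_p(\theta)>1/500$. For large $\Delta$, Vigoda's chain is thus resistant throughout $\Delta+2\le k\le1.2\Delta$.

Resistance also rules out contraction in other metrics, and perfect sampling by coupling from the past [PW96].

**Corollary 6.5.** Let $P$ be $\rho$-resistant, with $e^{-\rho n}\le1/2$.

1. Let $1\le\ell\le\rho n$, and let $d'$ be a metric on $\Omega$ with non-zero values in $[1,\Theta]$. Suppose that for all $x,y$, some coupling of $P^\ell(x,\cdot)$ and $P^\ell(y,\cdot)$ has expected distance at most $(1-\lambda)d'(x,y)$. Then
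$$\lambda\le\frac{\ln(2\Theta)}{\lfloor e^{\rho n}/\ell\rfloor}.$$
2. Let $\Phi_1,\Phi_2,\dots$ be independent, identically distributed random maps on $\Omega$, with $\Phi_1(x)$ distributed as $P(x,\cdot)$ for each $x$. For $T\le e^{\rho n}$, the map $\Phi_1\circ\dots\circ\Phi_T$ is constant with probability at most $e^{-\rho n}$.

*Proof.* Take $x\in\Omega_0$ and obtain $y$ by permuting the colours cyclically, so that $d(x,y)=n$.

For the first claim, iterate the given couplings. Fill in the intermediate steps of each copy independently, conditionally on their endpoints. This has lookahead $\ell$ by Example 2.3. After $j=\lfloor e^{\rho n}/\ell\rfloor$ blocks, the copies differ with probability at most $\Theta e^{-\lambda j}$. By resistance, this probability is at least $1/2$.

For the second claim, reversing the order of composition does not change the law. Applying the maps successively to $x$ and $y$ gives a coupling with lookahead $0$. ∎

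## 7. Conclusions and Future Work

We have used inductive witnesses to bound all Markovian couplings of the standard colouring chains from below. For the Glauber dynamics on random regular graphs of large girth, the obstruction lies at Molloy's constant, and passing it requires linear lookahead. For flip dynamics, no choice of bounded flips brings Markovian couplings arbitrarily close to $\Delta$ colours.

Our constant $\varepsilon_0$ is small and presumably far from optimal. We have also not determined the Markovian threshold over all graphs, which may exceed $\alpha^*$ for the Glauber dynamics. Unbounded flips and heat-bath updates of larger blocks are not covered.

The argument of Section 3 uses only the locality of the chain and the stationarity of $\pi$. It would be interesting to find tests for other spin systems whose rapid mixing is known only by spectral methods.

## Appendix A. Branches in random regular graphs

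The argument is the usual first-moment proof of small-set expansion [HLW06], carried to depth $r$.

*Proof of Lemma 5.2.* We use the configuration model, which matches $\Delta n$ half-edges uniformly. It is simple with probability bounded away from zero, and is then a uniform $\Delta$-regular graph. Its expected number of cycles of any fixed length is bounded [Bol80].

A vertex that is not tree-like lies within distance $R$ of a cycle of length at most $2R+1$. The expected number of such vertices is therefore bounded, and Markov's inequality gives the first property.

For the second, put $M=2\Delta^r$, so that $\gamma=M^{-4}$. Fix a set $S$ of size $s\le2\gamma n$, and reveal $H(S)$ one edge at a time by breadth-first search from $S$. At most $Ms$ edges are revealed, and at most $Ms$ vertices are seen.

Call an edge a *collision* if it leads to a vertex already seen, including a vertex of $S$. Given the past, this has probability at most
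$$\frac{\Delta Ms}{\Delta n-2Ms}\le\frac{2Ms}n.$$
Hence the probability that some set of size $s$ has at least $3s$ collisions is at most
$$\binom ns\binom{Ms}{3s}\Big(\frac{2Ms}n\Big)^{3s}\le\Big(8eM^6\Big(\frac sn\Big)^2\Big)^s.$$
This is at most $(32e/M^2)^s\le2^{-s}$, and tends to zero for each fixed $s$. The sum over $s\ge1$ therefore tends to zero.

The edges that are not collisions form a forest with one tree for each vertex of $S$. Each of the $\Delta s$ half-edges at $S$ either belongs to a collision or leads to a subtree of this forest. That subtree is a branch unless a collision is incident with it. Each end of a collision thus excludes at most one half-edge at $S$. With fewer than $3s$ collisions, at least $(\Delta-6)s$ branches remain. ∎
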